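\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ad}{ad}
\def\Dn{\widehat{\mathrm{Diff}}(\mathbb C^n,0)}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\V{\mathbb V}
\def\F{\mathcal F}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\fr{\mathfrak r}
\def\fs{\mathfrak s}
\def\fu{\mathfrak u}
\def\fX{\mathfrak X}
\def\ab{\mathrm{ab}}
\numberwithin{equation}{section}

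\begin{document}

\title[Holonomy of quasi-projective leaves in any codimension]
{Holonomy representations of quasi-projective leaves in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37F75; 14F35; 14D07}
\keywords{Quasi-projective groups; Formal diffeomorphisms; Period maps.}

\begin{abstract}
We show that a representation of a quasi-projective fundamental group by formal diffeomorphisms in $n$ variables has finite-dimensional Zariski closure along the fibers of a map to a variety of dimension at most $6n$. If the Lie algebra of the Zariski closure is infinite-dimensional and prime, the representation itself factors, up to a finite normal subgroup, through a variety of dimension at most $n$. Nothing is assumed about the linear part.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}

\subsection{Statement of the main results}
The group $\Dn$ of formal diffeomorphisms of $(\C^n,0)$ is the inverse limit of the algebraic groups of $k$-jets, and so it has a Zariski topology. Throughout, $X$ is a connected quasi-projective manifold,
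\[
\rho:\pi_1(X)\longrightarrow \Dn
\]
is a representation, $G$ is the Zariski closure of its image, and $\fg$ is the Lie algebra of $G$. A \emph{fibration} $X\dashrightarrow B$ is a dominant rational map with irreducible general fiber. This fiber is denoted by $F$.

\begin{THM}\label{THM:A}
For every $\rho$ there is a fibration $X\dashrightarrow B$ with $\dim B\le 6n$ such that $\rho(\pi_1(F))$ has finite-dimensional Zariski closure. In particular $\rho(\pi_1(F))$ is a linear group, and its elements are determined by their jets of some fixed order.
\end{THM}

The bound has the right order of magnitude. Indeed, for a product of $n$ curves, each with a non-solvable representation in one variable, one needs $\dim B=n$. We do not know whether $6n$ can be replaced by $n$. The finite-dimensional part cannot be removed, as the rank two representations attached to Hilbert modular varieties show.

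The bound $n$ does hold under an irreducibility assumption. Call $\fg$ \emph{prime} if no two non-zero ideals of $\fg$, equal or not, commute.

\begin{THM}\label{THM:B}
If $\fg$ is infinite-dimensional and prime, there is a fibration $X\dashrightarrow B$ with $\dim B\le n$ such that $\rho(\pi_1(F))$ is finite. Thus, after shrinking $X$ and $B$, the quotient of $\rho$ by a finite normal subgroup factors through $\pi_1(B)$.
\end{THM}

The hypothesis holds whenever $\fg$ depends on an arbitrary function of $n$ variables. By this we mean that there is a non-zero linear differential operator $P$ such that $P(h)\in\fg$ for every series $h$ of large enough order. (If $v,w$ lie in commuting ideals, the operator $h\mapsto[w,[v,P(h)]]$ is zero, while its symbol is the product of those of $w$, $v$ and $P$.) So Theorem \ref{THM:B} applies when the image of $\rho$ is Zariski dense in $\Dn$, or in the volume preserving ($n\ge2$), symplectic or contact group.

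\begin{COR}\label{COR:C}
If $X$ is projective, of Picard number one and of dimension greater than $6n$, then every representation $\pi_1(X)\to\Dn$ has finite-dimensional Zariski closure.
\end{COR}

\subsection{Context}
The holonomy of an algebraic leaf of a codimension $n$ foliation is a representation of the kind above. For $n=1$, Claudon, Loray, Pereira and Touzet proved that it is virtually abelian or factors, modulo a finite center, through an orbicurve. They treated compact K\"ahler manifolds in \cite{CLPT1} and quasi-projective ones in \cite{CLPT2}. Theorem \ref{THM:B} for $n=1$ is the non-solvable case of the latter result. Their motivation was the dichotomy proposed in \cite{CLLPT} for codimension one foliations: the transverse dynamics should either be governed by a finite-dimensional Lie group or come from a surface. Theorems \ref{THM:A} and \ref{THM:B} establish a dichotomy of this nature for the holonomy of algebraic leaves in every codimension. We make no claim about the ambient foliation.

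For linear representations, factorization theorems were obtained by Zuo, Katzarkov, Jost--Zuo and Corlette--Simpson, among others \cite{Zuo,Kat,JZ,CS}. They concern reductive groups. The non-linear terms of $\rho$ lie in a pro-unipotent group, and the difficulty is to get a bound which does not depend on the order of the jets.

Our main tool is the Ax--Schanuel theorem for period maps \cite{BT,Chiu,GK}, in the differential form of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. The principle that Griffiths transversality forces atypical intersections is due to Baldi, Klingler and Ullmo \cite{BKU}. Khelifa \cite{Khe} used it to bound the dimension of pure period images linearly in the Hodge numbers, and his result is the closest in method to ours. The use of Hodge theory on pro-unipotent extensions of monodromy groups goes back to Hain \cite{Hain}.

\subsection{Strategy of proof}
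In Section \ref{S:hodge} we assume that the reductive part of $\rho$ comes from integral variations of Hodge structure. The jets of $\rho$ then fit in a tower of variations of mixed Hodge structure, whose period map takes values in a graded Lie algebra acting on $(\C^n,0)$. We ask that the period map fix the generic point of $(\C^n,0)$. This imposes infinitely many equations, but by transversality $n$ of them imply the others. The Ax--Schanuel theorem turns this excess into an algebraic subvariety of codimension at most $n$ with small monodromy.

In Section \ref{S:linear} we reduce to that situation, at the cost of a codimension bounded by the rank of the reductive part. The theorems are deduced in Section \ref{S:proofs}.

\section{Representations of Hodge type}\label{S:hodge}

\subsection{Zariski closures and subvarieties}
This subsection applies to any $\rho$. The Lie algebra $\fX_n$ of $\Dn$ consists of the derivations of $\C[[z]]=\C[[z_1,\dots,z_n]]$ preserving the maximal ideal. Lie ideals and derived algebras are always taken closed, and linear maps are continuous.

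Diffeomorphisms tangent to the identity form a pro-unipotent group. Hence $G$ has finitely many components, and $G^\circ=R\ltimes U$ with $U$ pro-unipotent and $R$ reductive. After a formal change of coordinates, $R\subset GL_n(\C)$. We write $T$ for the connected center of $R$, and $\fr$, $\fu$ for the Lie algebras of $[R,R]$, $U$. A connected closed normal subgroup $N$ of $G^\circ$ has Levi decomposition $(N\cap R)\ltimes(N\cap U)$. If $G$ is connected and $V$ is an irreducible $R$-module, Zariski density gives an injection
\begin{equation}\label{E:H1}
\Hom_R(\fu^{\ab},V)=H^1(G,V)\hookrightarrow H^1(X,V).
\end{equation}

A \emph{subvariety} of $X$ will be a finite morphism $Y\to X$ with $Y$ normal and irreducible. We denote by $G_Y$ the identity component of the Zariski closure of $\rho(\pi_1(Y))$. It does not change when $Y$ is replaced by a dense open subset or by a finite cover.

We say that $X$ has \emph{enough} subvarieties with a given property if these are not all contained in a countable union of proper Zariski closed subsets. To find enough subvarieties with a condition on $G_Y$, we may shrink $X$ or pass to a finite \'etale cover. We may also argue in several steps, replacing $X$ by the smooth locus of a subvariety already found. The codimensions then add up.

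\begin{lemma}\label{L:kollar}
There is a countable union $\Sigma\subset X$ of proper Zariski closed subsets such that, for $Y\not\subset\Sigma$, the group $G_Y$ is normal in $G^\circ$. Moreover there is a fibration $X\dashrightarrow B$ with $\dim B\le\codim Y$ such that $G_F$ is the product of the finitely many $G$-conjugates of $G_Y$. If $X$ is projective, this fibration is almost holomorphic.
\end{lemma}
\begin{proof}
The normalizations of the closed irreducible subsets of $X$ fall into countably many topologically locally trivial families \cite[\S2]{Kol}. Let $\Sigma$ be the union of the closures of the images of the families which do not dominate $X$. If $Y$ belongs to a dominating family $\mathcal Y$, the image of $\pi_1(Y)$ in $\pi_1(X)$ is normalized by that of $\pi_1(\mathcal Y)$, which has finite index. So $G_Y$ is normal in $G^\circ$.

Let $N$ be the product of its conjugates. The Shafarevich map of $\rho^{-1}(N)$ (\cite[Theorem 4.1]{Kol}, see also \cite{Cam}) is a fibration, almost holomorphic if $X$ is projective. It contracts a subvariety $Y'$ through a very general point if and only if $G_{Y'}\subset N$. Hence it contracts the very general member of $\mathcal Y$, and $G_F\subset N$. As $G_F$ is normal in $G$ and contains a conjugate of $G_Y$, it equals $N$.
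\end{proof}

\subsection{The period map}\label{SS:period}
A complex local system is a \emph{Hodge local system} if each of its composition factors is a direct summand of a complexified polarizable integral variation of Hodge structure. This class is stable under tensor products, duals, subquotients, pull-backs and $\Aut(\C)$. We say that $\rho$ is \emph{of Hodge type} if $G$ is connected and has a central diagonalizable subgroup $C$ such that all finite-dimensional algebraic representations of $G/C$ give Hodge local systems. This passes to subvarieties, up to finite covers.

From now on, a \emph{variation} is an admissible graded-polarizable integral variation of mixed Hodge structure.

\begin{lemma}\label{L:embed}
Every Hodge local system embeds in the complexification of a variation.
\end{lemma}
\begin{proof}
We follow D'Addezio and Esnault \cite[Theorem 1.1]{DE}. They show that for two variations $\V'$, $\V''$ the universal extension of rational local systems
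\[
0\to\V'\to\V\to H^1(X,\V''^*\otimes\V')\otimes\V''\to0
\]
underlies an admissible graded-polarizable variation. It has an invariant lattice, because both ends have one and $\pi_1(X)$ is finitely generated. It remains universal over $\C$. So any extension of a summand of $\V''_\C$ by a subsystem of $\V'_\C$ embeds in $(\V\oplus\V'')_\C$, by \cite[Proposition 3.4]{DE}. Conclude by induction on the length.
\end{proof}

For the rest of this section $\rho$ is of Hodge type, and $d=\dim X$. By the lemma there are variations $\V_k$, each a direct summand of the next, whose connected algebraic monodromy groups $M_k$ have an inverse limit which maps onto $G/C$. Put
\[
\fm=\varprojlim \Lie M_k\otimes\C .
\]
By Deligne's theorem \cite[4.2.9]{Del}, the connected monodromy group of a variation is an extension of a semisimple group by the unipotent subgroup acting trivially on $\mathrm{gr}^W$. Hence $C^\circ=T$ and $\fg=\Lie T\times(\fr\ltimes\fu)$, and we get a surjective morphism
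\[
\varrho:\fm\longrightarrow\fr\ltimes\fu\subset\fX_n .
\]

Choose a base point $x_0$ which is Hodge generic for every $\V_k$. We also require that, for every $k$ and every quotient over $\Q$ of the generic Mumford--Tate group of $\V_k$, the period map of this quotient has maximal rank at $x_0$. This excludes countably many proper analytic subsets of the universal cover. So $x_0$ can avoid any given countable union of proper Zariski closed subsets.

For a pointed subvariety $(Y,y_0)\to(X,x_0)$, let $\fm_Y\subset\fm$ be the limit of the monodromy Lie algebras of the $\V_k$ on $Y$. Then $\varrho(\fm_Y)$ is the projection of $\Lie G_Y$ to $\fr\ltimes\fu$. We will use four standard facts.
\begin{enumerate}
\item[(H1)] Deligne's splitting at $x_0$ gives a Lie algebra bigrading $\fm=\prod_{p+q\le0}\fm^{p,q}$, with $\varrho(W_{-1}\fm)=\fu$. Complex conjugation exchanges $\prod_{p\le-j}\fm^{p,q}$ and $\prod_{q\le-j}\fm^{p,q}$. We put $\fm^p=\prod_q\fm^{p,q}$ and $\fm^-=\prod_{p<0}\fm^p$.
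\item[(H2)] Each $\fm_Y$ is a bigraded ideal of $\fm$, defined over $\Q$.
\item[(H3)] In a flat trivialization near $x_0$, the Hodge filtrations are $\F_x=\exp(a(x))\F_{x_0}$ for a unique $a:(X,x_0)\to(\fm^-,0)$, holomorphic at each level $k$. The germ $(Y,y_0)$ is mapped by $a$ into $\fm_Y^-$.
\item[(H4)] At each level $k$, the map $a$ modulo $\fm_Y^-$ has constant rank near $x_0$.
\end{enumerate}
Indeed, by Andr\'e's theorem \cite[Theorem 1]{And}, applied to $X$ and to a resolution of $Y$, the connected monodromy groups are normal in the Mumford--Tate group at $x_0$. This gives (H1) and (H2). The quotient by the monodromy group of $Y$ has constant period map on $Y$, by the theorem of the fixed part. This gives (H3), and (H4) holds by the choice of $x_0$.

\subsection{The Ax--Schanuel theorem}
The next lemma is a case of the results of \cite{BCFN}. We include their argument, since we need it for formal germs.

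\begin{lemma}\label{L:AS}
Let $Z$ be a reduced irreducible formal germ in $X$ at $x_0$. Let $Y$ be the normalization of its Zariski closure, pointed by a branch containing $Z$. If $u_1,\dots,u_r$ are independent linear forms on $\fm_Y^-$, then the functions $u_i\circ a|_Z$ generate a field of transcendence degree at least $r-d$ over $\C$.
\end{lemma}
\begin{proof}
Fix a level $k$ through which the $u_i$ factor. Let $N$ be the connected monodromy group of $\V=\V_k\otimes\C$ on $Y$, with Lie algebra $\fn$. Lift $Z$ to $Y$. Give the flat bundle its regular singular algebraic structure, for which the Hodge filtration is algebraic. Consider the bundle of linear isomorphisms $\V_{y_0}\to\V_y$ over $Y$, with its connection form $\Omega$ and its horizontal germ of section $h$ through the identity. Let $Q$ be the Zariski closure of the image of $h$. By Schlesinger's density theorem, the fibers of $Q\to Y$ are finite unions of $N$-orbits, $\Omega|_Q$ takes values in $\fn$, and every horizontal leaf of $Q$ is Zariski dense. Let $Q'\subset Q$ be the Zariski closure of $h(Z)$. It dominates $Y$.

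Consider the rational map $\gamma:q\mapsto\Omega(T_qQ')$ from $Q'$ to a Grassmannian of $\fn$. Since $d\Omega=-\frac12[\Omega,\Omega]$, vector fields in $\ker\Omega|_{Q'}$ preserve $\Omega|_{Q'}$. Hence $d\gamma$ vanishes on this kernel. As $\Omega$ vanishes on $h(Z)$, the map $\gamma$ is constant on $h(Z)$, and therefore on $Q'$. Its value $\fh$ is a Lie subalgebra, by the same equation.

Let $H$ be the smallest algebraic subgroup of $N$ whose Lie algebra contains $\fh$. On $Q'H$ the form $\Omega$ takes values in $\Lie H$. So at a general point $Q'H$ is tangent to the whole horizontal distribution, and it is dense in $Q$. This forces $H=N$. By Chevalley's theorem, $\fh\supset[\fn,\fn]$. But $N/[N,N]$ is a vector group, so $\fh$ is algebraic and $\fh=\fn$. In particular $\dim Q'\ge\dim N$.

Finally, the map $q\mapsto q^{-1}(\F)$ from $Q$ to the flag variety of $\V_{y_0}$ is algebraic and $N$-equivariant. It sends $h(Z)$ to $\exp(a|_Z)\F_{x_0}$, which lies in the open chart $\exp(\fn^-)\F_{x_0}\simeq\fn^-$ of the orbit $N\F_{x_0}$. Its fibers over this orbit have dimension at most $d+\dim N-\dim\fn^-$. So the image of $Q'$ has codimension at most $d$ in $\fn^-$, and the lemma follows.
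\end{proof}

\subsection{Transversality}
Let $\varphi:\fm\to\fX_l$ be any morphism of Lie algebras. Let $z=(z_1,\dots,z_l)$, and let $x=(x_1,\dots,x_d)$ be coordinates centered at $x_0$. For $\alpha=\sum\alpha_{-j}\in\fm^-$, write
\[
\exp\Big(\sum_{j\ge1}t^j\varphi(\alpha_{-j})\Big)z=z+\sum_{j\ge1}t^jP_j(\alpha,z).
\]
Each $P_j$ is an $l$-tuple of power series in $z$, and each of their coefficients is a polynomial in finitely many linear forms on $\fm^-$. Moreover
\begin{equation}\label{E:linear}
P_j(\alpha,z)=\varphi(\alpha_{-j})z+(\text{terms of degree}\ge2\text{ in }\alpha).
\end{equation}
Put $y_j=P_j(a(x),z)\in\C[[x,z]]^l$. These series vanish for $x=0$. We say that $\varphi$ has \emph{cost at most $e$} if some prime ideal $\fp\subset(x)$ of $\C[[x,z]]$, of height at most $e$, contains the components of $y_j$ for all large $j$.

\begin{lemma}\label{L:cost}
\begin{enumerate}
\item Every $\varphi:\fm\to\fX_l$ has cost at most $l$.
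\item Suppose that $z=(z',z'')$ and that, for $\alpha\in\fm^{-1}$,
\[
\varphi(\alpha)=A'_\alpha z'\cdot\partial_{z'}+\big(A''_\alpha z''+c_\alpha(z')\big)\cdot\partial_{z''},
\]
where $A'_\alpha$, $A''_\alpha$ are constant matrices and the $A''_\alpha$ are strictly upper triangular. If $\{A'_\alpha z':\alpha\in\fm^{-1}\}$ has dimension at most $e$ for every vector $z'$, then $\varphi$ has cost at most $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
The form $\exp(-a)\,d\exp(a)$ takes values in $\fm^-$, and in $\prod_{p\ge-1}\fm^p$ by Griffiths transversality. So it equals its part of degree $-1$, which is $da_{-1}$. This is an identity between Lie series in $a$ and $da$. Multiply degree $-j$ by $t^j$ and apply $\varphi$. We find that the algebra automorphism $\Phi=\exp(\sum t^j\varphi(a_{-j}))$ satisfies $d\Phi=t\,\Phi\circ\varphi(da_{-1})$, where $d$ is the differential in $x$. Since $y_1=\varphi(a_{-1})z$, the series $y=\Phi(z)=z+\sum t^jy_j$ satisfies
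\begin{equation}\label{E:ode}
dy=t\,(dy_1)(x,y).
\end{equation}

Let $K$ be the fraction field of $\C[[z]]$. The localization of $\C[[x,z]]$ at $(x)$ contains $K$ and has completion $K[[x]]$. In characteristic zero, a series in $K[[x]]$ without constant term lies in the radical of the ideal of its partial derivatives. By faithful flatness we deduce:
\begin{itemize}
\item[$(*)$] a prime $\fp\subset(x)$ which contains all the derivatives $\partial g/\partial x_i$ of some $g\in(x)$ also contains $g$.
\end{itemize}

(1) Take $\fp\subset(x)$ minimal over the components of $y_1$. Its height is at most $l$. By \eqref{E:ode}, for $j\ge2$ the coefficients of $dy_j$ lie in the ideal generated by the components of $y_1,\dots,y_{j-1}$. By $(*)$ and induction, all the $y_j$ vanish modulo $\fp$.

(2) Write $y_j=(y_j',y_j'')$ and take $\fp\subset(x)$ minimal over the components of $y_1'$. These components are $K$-linear combinations of at most $e$ of them, so $\fp$ has height at most $e$. As before, all the $y_j'$ vanish modulo $\fp$. For $j\ge2$, equation \eqref{E:ode} then gives
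\[
dy_j''\equiv dA''_{a_{-1}(x)}\,y''_{j-1}\pmod{\fp}.
\]
By $(*)$ and induction, the last $j-1$ components of $y_j''$ lie in $\fp$. So $y_j\equiv0$ for large $j$.
\end{proof}

\subsection{Subvarieties with bounded Hodge types}
The equations $P_j=0$ are not algebraic at any finite level $k$, and the locus they define in $X$ depends on the formal parameter $z$. So Lemma \ref{L:AS} does not apply to this locus. We will apply it to the limit of the locus as $z\to0$, and carry the conclusion back by means of derivations.

\begin{prop}\label{P:key}
If $\varphi:\fm\to\fX_l$ has cost at most $e$, there is a pointed subvariety $Y$ of codimension at most $e$ such that $\varphi(\fm_Y^{-j})=0$ for all large $j$.
\end{prop}
\begin{proof}
Let $\fp$ be as in the definition, with $y_j\equiv0$ for $j\ge j_0$. The ring $\mathcal A=\C[[x,z]]/\fp$ is a complete local domain of dimension at least $d+l-e$. Let $\fq\subset\mathcal A$ be a minimal prime over $(z)$. It is non-zero and has height at most $l$. So $\mathcal A/\fq$ is the ring of a formal germ $Z$ in $X$ of dimension at least $d-e$. Let $Y$ be as in Lemma \ref{L:AS}, and put $\fn=\fm_Y$. Then $\codim Y\le e$.

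\emph{Coordinates.} Choose a homogeneous basis $(u_i)_{i\in I}\cup(v_i)_{i\in I'}$ of the continuous dual of $\fm^-$, such that the $v_i$ form a basis of the annihilator of $\fn^-$. Let $\epsilon_i$ be the element dual to $u_i$. The $\epsilon_i$ are homogeneous and span a dense subspace of $\fn^-$. By composing with $a$, we also regard $u_i,v_i$ as elements of $\C[[x]]$.

Choose among the $v_i$ a maximal family $b=(b_1,\dots,b_m)$ with independent differentials at $x_0$. By (H4), every $v_i$ is a power series $v_i(b)$. By (H3), the $b_\mu$ vanish on $Z$, so they lie in $\fq$. By Lemma \ref{L:AS}, there is a set $I_0\subset I$ with at most $d$ elements such that the $u_i$, $i\notin I_0$, are algebraically independent in $\mathcal A/\fq$.

\emph{Derivations.} Choose a discrete valuation ring of the fraction field of $\mathcal A$ dominating $\mathcal A_\fq$. Let $\mathcal O$ be its completion and $s$ a uniformizer. Non-zero polynomials in the $u_i$, $i\notin I_0$, are units of $\mathcal O$. So these $u_i$ generate a purely transcendental subfield of $\mathcal O$ over $\C$. Extend it to a coefficient field $\kappa$, so that $\mathcal O=\kappa[[s]]$. For $i\notin I_0$, extend $\partial/\partial u_i$ to $\kappa$, and then to $\mathcal O$ coefficientwise. We obtain continuous derivations $D_i$ of $\mathcal O$ with
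\[
D_iu_{i'}=\delta_{ii'}\qquad(i,i'\notin I_0).
\]

For $j\ge j_0$ we have $P_j(u,v(b),z)=0$ in $\mathcal O$. The left side is a power series in $(b,z)$ whose coefficients are polynomials in the $u_i$. It converges $s$-adically, because the components of $b$ and $z$ lie in $s\mathcal O$. We may thus apply $D_i$ term by term:
\[
\frac{\partial P_j}{\partial u_i}
+\sum_{i'\in I_0}\frac{\partial P_j}{\partial u_{i'}}D_iu_{i'}
+\sum_{\mu=1}^m\frac{\partial P_j}{\partial b_\mu}D_ib_\mu
+\sum_{\nu=1}^l\frac{\partial P_j}{\partial z_\nu}D_iz_\nu=0 .
\]
Consider the infinite matrix $(\partial P_j/\partial u_i)$, with columns indexed by $i\in I$ and $l$ rows for each $j\ge j_0$. Its entries lie in $\mathcal A$. The relation shows that all its columns are combinations of $|I_0|+m+l$ fixed columns. So its minors of size greater than $2d+l$ vanish in $\mathcal A$.

\emph{Conclusion.} Since $\fp\subset(x)$, these minors vanish in $\C[[z]]$ after setting $x=0$. By \eqref{E:linear}, the block $(j,i)$ then becomes $\varphi(\epsilon_i)z$ if $\epsilon_i$ has degree $-j$, and zero otherwise. Hence $\varphi(\fn^{-j})\ne0$ for at most $2d+l$ values of $j\ge j_0$.
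\end{proof}

Write $\bar\varphi(\alpha)=\overline{\varphi(\bar\alpha)}$, where conjugation acts on $\fX_l$ through the coefficients.

\begin{cor}\label{C:two}
Suppose that $\varphi$ and $\bar\varphi$ have cost at most $e$. There are pointed subvarieties $Y_1,Y_2$ of codimension at most $e$ such that the ideal $\fa=\fm_{Y_1}\cap\fm_{Y_2}$ satisfies $\varphi(\fa^{p,q})=0$ for all but finitely many $(p,q)$. In particular $\varphi(W_{-1}\fa)$ is nilpotent. There is also a pointed subvariety $Y_3$ of codimension at most $2e$ with $\fm_{Y_3}\subset\fa$.
\end{cor}
\begin{proof}
Apply Proposition \ref{P:key} to $\varphi$ and to $\bar\varphi$. By (H1) and (H2), $\varphi$ kills $\fm_{Y_1}^{p,q}$ for $p\ll0$ and $\fm_{Y_2}^{p,q}$ for $q\ll0$. As $p+q\le0$, only finitely many bidegrees remain. For $Y_3$, normalize a component of $Y_1\times_XY_2$ through the base point. Its codimension is at most $2e$ because $X$ is smooth.
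\end{proof}

\subsection{Synthesis}
For a simple factor $\fs$ of $\fr$, let $o(\fs)$ be the largest dimension of $\fs z$ for $z\in\C^n$. Let $o(\fr)$ be the sum of these numbers over all simple factors.

\begin{thm}\label{T:hodge}
Let $\rho$ be of Hodge type.
\begin{enumerate}
\item If $\fg$ is infinite-dimensional and prime, $X$ has enough subvarieties $Y$ of codimension at most $n$ with $G_Y$ trivial.
\item In general, $X$ has enough subvarieties $Y$ of codimension at most $2n+2o(\fr)$ with $G_Y$ finite-dimensional.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma \ref{L:cost}(1), Corollary \ref{C:two} applies to $\varphi=\varrho$ with $e=n$.

(1) A prime Lie algebra has no non-zero nilpotent ideal. So $T$ is trivial and $\varrho(W_{-1}\fa)=0$. Then $\varrho(\fa)$ commutes with $\fu=\varrho(W_{-1}\fm)\neq0$, whence $\varrho(\fa)=0$. Therefore the ideals $\varrho(\fm_{Y_1})$ and $\varrho(\fm_{Y_2})$ commute, and one of them is zero.

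(2) After replacing $X$ by $Y_3$, of codimension at most $2n$, we may assume that $\fu$ is nilpotent. We show by induction on the number of simple factors of $\fr$ that codimension $2o(\fr)$ is now sufficient.

Let $E=\fu^{\ab}$. Call a simple factor $\fs$ of $\fr$ \emph{unbounded} if infinitely many non-isomorphic irreducible $\fs$-modules occur in $E$. Write $\fr=\fr_1\times\fr_2$, where $\fr_1$ is the sum of the unbounded factors. If $\fr_1=0$, finitely many irreducible $R$-modules occur in $E$, each with finite multiplicity by \eqref{E:H1}. Then $E$ is finite-dimensional, and so is the nilpotent algebra $\fu$. We may therefore assume $\fr_1\neq0$.

The grading of $\fm$ by $p$ descends to each simple factor $\fs$ of $\fr$, since derivations of a semisimple algebra preserve its ideals. The algebra $\fs$ is a complex factor of a $\Q$-simple factor $\fs_\Q$ of some $\mathrm{gr}^W_0\Lie M_k$. Now $\fs_\Q$ is not of type $(0,0)$. Otherwise it would define, on a finite cover of $X$, an integral variation with a definite polarization, hence with finite monodromy, whereas this monodromy is Zariski dense in the adjoint group. The complex factors of $\fs_\Q$ are permuted transitively by $\Aut(\C)$, and twisting $\rho$ by an element of $\Aut(\C)$ does not affect what we want to prove. So we may assume that the set $\mathcal S$ of factors of $\fr_1$ with non-trivial grading is not empty. Put $e=\sum_{\fs\in\mathcal S}o(\fs)$.

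We next construct an action of $\fr\ltimes E$ of cost at most $e$. Write $E=\bigoplus_LE_L\otimes L$, a finite sum over irreducible $\fr_2$-modules $L$. By complete reducibility there are embeddings of $\fr_1$-modules
\[
E_L\hookrightarrow E\hookrightarrow\fu\subset\C[[z']]\otimes\C^n,\qquad z'=(z_1,\dots,z_n).
\]
Let $\fr$ act on $\C^n$, and so on $z'$, through $\fr_1$ only. Put $V=\bigoplus_L\C^n\otimes L$. We obtain an embedding of $\fr$-modules $E\hookrightarrow\C[[z']]\otimes V$. On $\C^n\times V$, with coordinates $(z',z'')$, let $\fr$ act linearly and let $c\in E$ act as $c(z')\cdot\partial_{z''}$. This action of $\fr\ltimes E$ is faithful on $E$. Let $\varphi$ be its composition with $\fm\to\fr\ltimes E$.

The image of $\fm^-$ in $\fr$ is a subalgebra of nilpotent elements, so it is strictly triangular in some basis of $V$. Its projection to $\fr_1$ lies in the sum of the factors in $\mathcal S$. By Lemma \ref{L:cost}(2), $\varphi$ has cost at most $e$. The same argument applies to $\bar\varphi$. Let $\fa$ and $Y_3$ now be given by Corollary \ref{C:two} for this $\varphi$.

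We claim that $\fa$ maps to zero in every $\fs\in\mathcal S$. If not, it maps onto $\fs$, and some $\epsilon\in\fa^{p,-p}$ with $p\neq0$ has non-zero image in $\fs$. We have $[\epsilon,\fm]\subset\fa$, and $\varphi$ kills all but finitely many bidegrees of $\fa$. Hence a fixed power of $\ad\varphi(\epsilon)$ kills $\varphi(\fm)$. So the image of $\epsilon$ in $\fr$ is a nilpotent element, a fixed power of which kills $E$. Let $\eta$ be the dominant semisimple element attached to it by the Jacobson--Morozov theorem. On the irreducible module of highest weight $\lambda$, the order of nilpotency is $\lambda(\eta)+1$. Thus $\lambda(\eta)$ is bounded on the highest weights of $E$. The component of $\eta$ in $\fs$ is dominant and non-zero, so it is positive on all fundamental weights of $\fs$. It follows that $\fs$ is not unbounded, a contradiction.

So $Y_3$ has codimension at most $2e$, and no factor in $\mathcal S$ occurs in $G_{Y_3}$. The unipotent radical of $G_{Y_3}$ is still nilpotent, and the induction hypothesis concludes the proof.
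\end{proof}

\section{Representations with arbitrary linear part}\label{S:linear}

Let $S_1,\dots,S_r$ be the almost simple factors of $R$, and put $\widetilde R=T\times S_1\times\dots\times S_r$. Finitely generated complex linear groups are virtually torsion-free. After a finite \'etale cover we may therefore assume, in this section, that $G$ is connected and that $\pi_1(X)\to R$ lifts to
\[
\sigma=(\sigma_0,\sigma_1,\dots,\sigma_r):\pi_1(X)\longrightarrow\widetilde R,
\]
where each $\sigma_i$ has torsion-free image.

\subsection{Simple factors}
For $i\ge1$, the representation $\sigma_i$ is \emph{rigid} if its conjugacy class is open in $\Hom(\pi_1(X),S_i)$. It is then conjugate to a representation defined over a number field. Call the factor $S_i$ \emph{arithmetic} if $\sigma_i$ is rigid and is bounded at every finite place of that field. We quote the following two results on Zariski dense representations of quasi-projective groups in almost simple groups.

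\begin{thm}\label{T:linear}
\begin{enumerate}
\item If $S_i$ is not arithmetic, there is a fibration $X\dashrightarrow B$ with $\dim B\le\rk S_i$ such that $\sigma_i(\pi_1(F))$ is finite.
\item If $S_i$ is arithmetic, every algebraic representation of $S_i$ gives, through $\sigma_i$, a Hodge local system.
\end{enumerate}
\end{thm}

Part (1) is the factorization theorem for non-rigid and for $p$-adically unbounded representations, due to Zuo \cite{Zuo} and Jost--Zuo \cite{JZ}. See also \cite{Kat}, and \cite{BDDM,CDY} for recent treatments of the harmonic maps involved. It is usually stated on a modification of a finite \'etale cover, and the argument of Lemma \ref{L:kollar} brings it down to $X$. In part (2), all Galois conjugates of $\sigma_i$ are rigid, so they underlie polarized complex variations of Hodge structure \cite[Chapter 10]{Moc}. Integrality then gives the conclusion by Simpson's argument \cite[Theorem 5]{Sim}, \cite[\S7]{LS}.

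Following \cite[Definition 1.4]{EK}, call a local system \emph{arithmetic} if it is defined over a number field and if, for infinitely many places, its $\ell$-adic realization is fixed up to isomorphism by the Galois group of some finitely generated field of definition of $X$. The local systems in (2) have this property. Indeed, as in \cite[Theorem 4]{Sim}, the Galois group acts continuously on the classes of $\ell$-adic representations in $S_i$, and the class of $\sigma_i$ is isolated. The property is stable under tensor products and pull-backs.

\subsection{Characters}
When $V$ is trivial, the next lemma is a form of the theorem of Arapura \cite{Ara} which is used in \cite{CLPT2}.

\begin{lemma}\label{L:character}
Let $V$ be an arithmetic local system on a quasi-projective manifold $Y$, and let $\chi$ be a character of $\pi_1(Y)$ with $H^1(Y,V\otimes\chi)\neq0$. Then $\chi$ has finite order on the fibers of a morphism whose image has dimension at most one.
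\end{lemma}
\begin{proof}
By a theorem of Esnault and Kerz \cite[Theorem 1.6]{EK}, each irreducible component of $\{\chi':H^1(Y,V\otimes\chi')\ne0\}$ has the form $\chi_0\cdot g^*\Hom(\pi_1(A),\C^*)$. Here $\chi_0$ has finite order, and $g:Y\to A$ is the map to a semi-abelian quotient of the quasi-Albanese variety. Take a component through $\chi$. It suffices to show that $\dim g(Y)\le1$, so suppose that $\dim g(Y)\ge2$.

We claim that $\mathcal K=Rg_*(V\otimes\chi_0)$ lies in perverse degrees $\ge2$. Put $\delta=\dim Y$. By Verdier duality, it is enough to show that $R^{2\delta-i}g_!L$ has support of dimension at most $i-2$, for every local system $L$. Take a stratum of dimension $s$ in this support, over which the fibers have dimension $f$. Then $i\ge2(\delta-f)$. If the preimage of the stratum is dense, then $\delta-f=s\ge2$. Otherwise $\delta-f\ge s+1$. In both cases $i\ge s+2$, which proves the claim.

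A perverse sheaf on $A$, twisted by a generic character $\psi$, has cohomology only in degree zero \cite[Theorem 4.3]{LMW}. Hence
\[
H^1(Y,V\otimes\chi_0\otimes g^*\psi)=H^1(A,\mathcal K\otimes\psi)=0
\]
for generic $\psi$. This contradicts the choice of the component.
\end{proof}

\subsection{Reduction to Hodge type}
For $Y\not\subset\Sigma$, the identity component of the Zariski closure of $\sigma(\pi_1(Y))$ is normal in $\widetilde R$. We write it as $\widetilde R_Y=T_Y\times\prod_{i\in I_Y}S_i$. Its image in $R$ is a Levi factor of $G_Y$.

\begin{prop}\label{P:reduction}
There are enough subvarieties $Y$ of $X$ such that
\begin{enumerate}
\item $\codim Y\le\rk\widetilde R-\rk\widetilde R_Y$;
\item the factors $S_i$, $i\in I_Y$, are arithmetic;
\item $T_Y$ is central in $G_Y$.
\end{enumerate}
On a finite \'etale cover of the smooth locus of such a $Y$, the representation $\rho$ is of Hodge type.
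\end{prop}
\begin{proof}
Take the product of the fibrations given by Theorem \ref{T:linear}(1) for all non-arithmetic factors. The components $Y$ of its very general fibers satisfy (1) and (2).

Suppose that $Y$ satisfies (1) and (2) but not (3). Pass to a finite \'etale cover of its smooth locus on which $\sigma$ and $\rho$ take values in $\widetilde R_Y$ and $G_Y$. The torus $T_Y$ acts non-trivially on the abelianization of the unipotent radical of $G_Y$. So this abelianization has an irreducible quotient $V\otimes\chi$, where $V$ is a representation of $\prod_{I_Y}S_i$ and $\chi$ is a non-trivial character of $T_Y$. By \eqref{E:H1}, $H^1(Y,V\otimes\chi)\ne0$. By Lemma \ref{L:character}, $Y$ has enough subvarieties $Y'$ of codimension at most one with $T_{Y'}\subset\ker\chi$. These again satisfy (1) and (2), and $\dim T_{Y'}<\dim T_Y$. After finitely many steps, (3) holds.

For the last assertion take $C=T_Y$. The irreducible representations of $G_Y/T_Y$ are tensor products of representations of arithmetic factors, and Theorem \ref{T:linear}(2) applies.
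\end{proof}

\section{Proofs of Theorems \ref{THM:A} and \ref{THM:B}}\label{S:proofs}

By Lemma \ref{L:kollar}, it suffices to find enough subvarieties $Y$ with $\codim Y\le6n$ and $G_Y$ finite-dimensional for Theorem \ref{THM:A}, and with $\codim Y\le n$ and $G_Y$ trivial for Theorem \ref{THM:B}. We may thus place ourselves in the setting of Section \ref{S:linear}.

\subsection{Proof of Theorem \ref{THM:A}}
Apply Proposition \ref{P:reduction}, and then Theorem \ref{T:hodge}(2) to the resulting $Y$. We get enough subvarieties with finite-dimensional group, of codimension at most
\[
\dim T+\sum_{i\notin I_Y}\rk S_i+2n+2\sum_{i\in I_Y}o(\Lie S_i)\ \le\ 2n+\dim T+2o(\fr).
\]
Here we used $\rk S_i\le o(\Lie S_i)$, which holds because a torus acting faithfully has an orbit of full dimension.

It remains to see that $\dim T+2o(\fr)\le4n$. Decompose $\C^n$ into irreducible $R$-modules. Their number is at least $\dim T$, and orbit dimensions are subadditive. So it is enough to show that $o(\fr)\le2w-1$ on an irreducible module of dimension $w$. Such a module is a character of $T$ times a tensor product of modules of distinct simple factors, of dimensions $w_1\ge\dots\ge w_k\ge2$. The first factor contributes at most $w$. If $k\ge2$, the others contribute at most
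\[
\sum_{i\ge2}(w_i^2-1)\le w_1\sum_{i\ge2}w_i-1\le w-1 .
\]
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{COR:C}}
The fibration just constructed is almost holomorphic, so its general fiber is compact. This fiber has positive dimension. If $B$ were not a point, a divisor of $B$ would give a non-zero effective divisor of $X$ disjoint from a general fiber. Such a divisor is ample, a contradiction. \qed

\subsection{Proof of Theorem \ref{THM:B}}
The subvarieties $Y$ of Proposition \ref{P:reduction} have codimension at most $\rk R\le n$. If $G_Y$ is trivial for all those not contained in $\Sigma$, we are done. So assume that $N=G_Y$ is non-trivial for some $Y\not\subset\Sigma$. We will show that $\rho$ is then of Hodge type on a Zariski open subset of $X$, so that Theorem \ref{T:hodge}(1) finishes the proof. The idea, taken from \cite[Section 2]{CLPT2}, is to read the linear part in the monodromy of a fibration.

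The torus $T_Y$ is the maximal torus of the center of $N$, so it is normal in $G$. As $\fg$ is prime, $T_Y$ is trivial. Thus $\widetilde R_Y$ is a product of arithmetic factors. By Lemma \ref{L:kollar}, after shrinking $X$ there is a topologically locally trivial fibration $f:X\to B$, over a smooth base, with $G_F=N$. The image of $\pi_1(F)$ in each of the remaining factors of $\widetilde R$ is finite and torsion-free, hence trivial. So $\rho(\pi_1(F))\subset NU$. Since $NU/N$ is torsion-free, the Zariski closure of $\rho(\pi_1(F))$ is exactly $N$.

Let $\fn=\Lie N$ and $\fu_N=\fn\cap\fu$. An irreducible $N$-module $V$ is a representation of $\widetilde R_Y$. Through the projection of $\sigma$ it defines a Hodge local system on $X$. We have an isomorphism of $\pi_1(X)$-modules
\[
\fu_N^{\ab}\simeq\prod_VV\otimes\Hom_N(\fu_N^{\ab},V)^*.
\]
By \eqref{E:H1} applied to $F$, the module $\Hom_N(\fu_N^{\ab},V)$ embeds $\pi_1(X)$-equivariantly in $H^1(F,V)$. The latter is the fiber of $f^*R^1f_*V$. By Saito's theory \cite{Sai}, a higher direct image of a variation under a topologically locally trivial fibration is a variation. So $f^*R^1f_*V$ is a Hodge local system.

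It follows that all composition factors of the $G$-module $\fu_N^{\ab}$ are Hodge local systems. The same holds for $\fu_N$, by taking brackets, and for $\fn/\fu_N=\Lie\widetilde R_Y$. Hence it holds for $\fn$.

Finally, let $C$ be the kernel of the action of $G$ on $\fn$. Its Lie algebra is an ideal which commutes with $\fn\neq0$, so it is zero. Thus $C$ is finite, and it is central because $G$ is connected. The group $G/C$ acts faithfully on $\fn$. So all its representations are obtained from finite-dimensional quotients of $\fn$ by sums, tensor products, duals and subquotients. Therefore $\rho$ is of Hodge type. \qed

\begin{thebibliography}{99}

\bibitem{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992).

\bibitem{Ara} D. Arapura, \emph{Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. \textbf{6} (1997).

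\bibitem{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. \textbf{217} (2019).

\bibitem{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. \textbf{235} (2024).

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem{BDDM} D. Brotbek, G. Daskalopoulos, Y. Deng and C. Mese, \emph{Pluriharmonic maps into buildings and symmetric differentials}, arXiv:2206.11835.

\bibitem{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem{Cam} F. Campana, \emph{Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France \textbf{122} (1994).

\bibitem{CLLPT} D. Cerveau, A. Lins Neto, F. Loray, J. V. Pereira and F. Touzet, \emph{Complex codimension one singular foliations and Godbillon--Vey sequences}, Mosc. Math. J. \textbf{7} (2007).

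\bibitem{Chiu} K. C. T. Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, arXiv:2101.10968.

\bibitem{CLPT1} B. Claudon, F. Loray, J. V. Pereira and F. Touzet, \emph{Compact leaves of codimension one holomorphic foliations on projective manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{51} (2018).

\bibitem{CLPT2} B. Claudon, F. Loray, J. V. Pereira and F. Touzet, \emph{Holonomy representation of quasi-projective leaves of codimension one foliations}, arXiv:1704.00484.

\bibitem{CS} K. Corlette and C. Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. \textbf{144} (2008).

\bibitem{DE} M. D'Addezio and H. Esnault, \emph{On the universal extensions in Tannakian categories}, Int. Math. Res. Not. (2022), arXiv:2009.14170.

\bibitem{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971).

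\bibitem{EK} H. Esnault and M. Kerz, \emph{Arithmetic subspaces of moduli spaces of rank one local systems}, Camb. J. Math. \textbf{8} (2020), arXiv:1902.02961.

\bibitem{GK} Z. Gao and B. Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, arXiv:2101.10938.

\bibitem{Hain} R. Hain, \emph{The Hodge de Rham theory of relative Malcev completion}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{31} (1998).

\bibitem{JZ} J. Jost and K. Zuo, \emph{Harmonic maps of infinite energy and rigidity results for Archimedean and non-Archimedean representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. \textbf{47} (1997).

\bibitem{Kat} L. Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.

\bibitem{Khe} N. Khelifa, \emph{Global variations of Hodge structures of maximal dimension}, arXiv:2412.07053.

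\bibitem{Kol} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).

\bibitem{LS} A. Langer and C. Simpson, \emph{Rank 3 rigid representations of projective fundamental groups}, Compos. Math. \textbf{154} (2018).

\bibitem{LMW} Y. Liu, L. Maxim and B. Wang, \emph{Generic vanishing for semi-abelian varieties and integral Alexander modules}, Math. Z. \textbf{293} (2019), arXiv:1707.09806.

\bibitem{Moc} T. Mochizuki, \emph{Kobayashi--Hitchin correspondence for tame harmonic bundles and an application}, Ast\'erisque \textbf{309} (2006).

\bibitem{Sai} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem{Sim} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{Zuo} K. Zuo, \emph{Factorizations of nonrigid Zariski dense representations of $\pi_1$ of projective algebraic manifolds}, Invent. Math. \textbf{118} (1994).

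\end{thebibliography}

\end{document}
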